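\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
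\DeclareMathOperator{\dv}{div}

\title{Hexagonal columnar pattern formation for isotropic filament energies with competing nonlocal interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that rotation invariant energies in three dimensions can have the hexagonal columnar phase as their exact ground state.

The competitors are periodic systems of rectifiable curves, which may bend, twist, link and cross. A local term rewards length, and a repulsive kernel with any summable power decay penalizes it. Near the critical coupling, and once microscopic loops are excluded, the optimal energy density is attained only by parallel straight lines through a triangular lattice. The threshold does not depend on the periodic box.

The same structure is optimal for stiff filaments with Coulomb, Yukawa or Riesz repulsion. It is also optimal for the sharp interface Ohta--Kawasaki energy of stiff round tubes, at every volume fraction below close packing.

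The proof lifts the sharp planar Fourier bound for the triangular lattice to curved filaments, and combines it with a rigidity estimate that is uniform in the volume.
\end{abstract}

\section{Introduction}

Let $\T$ be a flat three-dimensional torus, let $\Gamma$ be a finite family of closed rectifiable curves in $\T$ with total length $|\Gamma|$, and let $\widetilde\Gamma$ be its periodic lift to $\R^3$. For $J>0$ and $p>3$ we study
\begin{equation}\label{eq:F}
\Fc_{J,p}(\Gamma,\T)=\frac1{|\T|}\Big[-J|\Gamma|+\int_\Gamma\int_{\widetilde\Gamma}K(x-y)\dd s(y)\dd s(x)\Big],
\qquad K(\zeta)=\frac{1}{(1+|\zeta|^2)^{p/2}} .
\end{equation}
The first term is local and favours long curves. The second is nonlocal and keeps them apart. Both are isotropic. The curves carry no orientation, their number and topology are free, and their curvature does not appear in the energy. One may regard \eqref{eq:F} as a counterpart in codimension two of the functional of Daneri and Runa \cite{DR24}, in which the perimeter of a set competes with a power law interaction.

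Competition between local and nonlocal forces produces three classical morphologies in space: lamellae, hexagonally packed columns, and lattices of droplets. They are seen in block copolymers \cite{BF} and predicted in dense nuclear matter \cite{RPW}. A hexagonal array of rods was also proposed as an ordered state of repelling polymer chains in \cite{dG}. The mathematical problem is to derive such structures from an energy which prefers no direction.

For lamellae this has been achieved. Stripes were first obtained for models with a discrete symmetry group \cite{GS,GR,DR19}, and then in \cite{DR24} for isotropic kernels with decay $p\ge d+3$, near the critical coupling and in a fixed box. The isotropic Ohta--Kawasaki and Yukawa energies were treated recently by Reggiani \cite{Re} and in \cite{Cal}. In the plane, the universal optimality of the triangular lattice conjectured by Cohn and Kumar \cite{CK} was proved in \cite{OAI}. See \cite{FP} for uniqueness, and \cite{MS,LD} for planar Wigner and droplet crystals.

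The planar theorems decide how to arrange columns which are already straight and parallel. They do not explain why a three-dimensional system should be invariant in one direction. The closest result in space that we know is the theorem of Bezdek and Kuperberg \cite{BK}: no packing of straight congruent infinite cylinders is denser than the parallel hexagonal one. We know of no isotropic energy with a soft interaction for which hexagonal columns have been shown to be global minimizers.

In this paper we prove such a result. The critical coupling for \eqref{eq:F} is the self-energy per unit length of a straight line,
\[
J_c=\int_\R(1+z^2)^{-p/2}\dd z .
\]
Let $\Lambda\subset\R^2$ be the triangular lattice of covolume one, with minimal distance $a=(2/\sqrt3)^{1/2}$. A \emph{hexagonal array of density $\rho$} is a family of lines congruent to $\rho^{-1/2}\Lambda\times\R$. Its nonlocal energy per unit length is
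\[
e(\rho)=J_c\sum_{v\in\Lambda}\big(1+|v|^2/\rho\big)^{-(p-1)/2}.
\]
The function $\rho\mapsto\rho\,(e(\rho)-J)$ is strictly convex, and for $J>J_c$ it has a unique minimum point $\rho_J>0$. A \emph{loop} of $\Gamma$ is a closed curve of the lift $\widetilde\Gamma$. Very short loops behave like dust and have almost no self-energy, so we require loops to be longer than a fixed multiple of the core size of $K$.

\begin{theorem}\label{thm:main}
Let $p>3$. There exist $\ell_0,\hat\tau>0$, depending only on $p$, with the following property. Let $\T$ be any flat torus and let $\Gamma$ have no loops shorter than $\ell_0$.
\begin{itemize}
\item[(i)] If $J\le J_c$, then $\Fc_{J,p}(\Gamma,\T)\ge0$, with equality only for $\Gamma=\emptyset$.
\item[(ii)] If $J_c<J<J_c+\hat\tau$, then
\[
\Fc_{J,p}(\Gamma,\T)\ge\rho_J\,(e(\rho_J)-J),
\]
with equality if and only if $\widetilde\Gamma$ is a hexagonal array of density $\rho_J$.
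\end{itemize}
\end{theorem}

Thus the minimizers are exactly the hexagonal arrays in every torus that can carry one of density $\rho_J$. This includes all cubes whose side is an integer multiple of $a\sqrt{3/(2\rho_J)}$, with the lines parallel to a main diagonal.

For slowly decaying kernels we obtain the same conclusion for stiff filaments. Put $g_t(\zeta)=e^{-\pi t|\zeta|^2}$ and let
\begin{equation}\label{eq:cm}
K=\int_0^\infty g_t\dd\nu(t),\qquad \nu\ge0,\quad \operatorname{spt}\nu=(0,\infty),\quad K(\zeta)<\infty\ \text{ for }\zeta\ne0 .
\end{equation}
This class contains the Coulomb and Yukawa kernels and $|\zeta|^{-s}$ for every $s>0$. It is invariant under dilations, so we fix the density to be one, that is $|\Gamma|=|\T|$. Define
\begin{equation}\label{eq:W}
\Wc_K(\Gamma,\T)=\int_0^\infty\Big[\frac1{|\T|}\int_\Gamma\int_{\widetilde\Gamma}g_t(x-y)-\max\{t^{-3/2},t^{-1/2}\}\Big]\dd\nu(t).
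\end{equation}
The subtracted term does not depend on $\Gamma$. For small $t$ it accounts for a neutralizing background, as in \cite{PS}. For large $t$ it removes the self-energy of a straight line, as in O'Hara's knot energies \cite{OH}. We will see that \eqref{eq:W} is well defined in $(-\infty,+\infty]$. Let $\Wc_K^{\rm hex}$ be its value on a hexagonal array, which is finite, and let $\kappa$ denote the curvature vector.

\begin{theorem}\label{thm:stiff}
Let $K$ satisfy \eqref{eq:cm} and let $\ell>0$. There is $b_0=b_0(K,\ell)$ such that, for all $b\ge b_0$, every flat torus $\T$ and every $\Gamma$ of class $W^{2,2}$ with density one and no loops shorter than $\ell$,
\[
\Wc_K(\Gamma,\T)+\frac b{|\T|}\int_\Gamma|\kappa|^2\ \ge\ \Wc_K^{\rm hex}.
\]
Equality holds if and only if $\widetilde\Gamma$ is a hexagonal array.
\end{theorem}

The columns need not be thin. We call $E\subset\T$ a \emph{system of tubes of radius $r_0$} if it is the $r_0$-neighbourhood of an embedded $C^{1,1}$ family $\Gamma$ whose lift has reach larger than $r_0$. Up to scaling, the next statement covers every radius and every volume fraction below the close packing value $\pi/\sqrt{12}$.

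\begin{theorem}\label{thm:tubes}
Let $0<r_0<a/2$ and $\phi=\pi r_0^2$. There is $b_0=b_0(r_0)$ such that the following holds for $b\ge b_0$ and every flat torus $\T$. For every system of tubes $E$ of radius $r_0$ with $|E|=\phi|\T|$, the energy density
\[
\frac1{|\T|}\Big[\Per(E)+\|\chi_E-\phi\|_{\dot H^{-1}(\T)}^2+b\int_\Gamma|\kappa|^2\Big]
\]
is at least that of the straight cylinders of radius $r_0$ around $\Lambda\times\R$. Equality holds if and only if the lift of $E$ is congruent to this set.
\end{theorem}

Two limitations should be stated. First, the filamentary nature of the competitors is part of our models. We do not prove that tubes minimize the Ohta--Kawasaki energy, or the energy of \cite{DR24}, among all sets, and that question remains open. Second, we use one deep external result: the existence of sharp planar Fourier minorants of Gaussians (Theorem~\ref{thm:planar}), whose proof in \cite{OAI} is computer assisted. We need no quantitative information on these minorants.

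Our starting point is that a radial Fourier multiplier on $\R^2$ is also one on $\R^3$. A similar change of dimension is used for lamellae in \cite{Re}. The lifted planar minorant need not lie below the Gaussian, but its integral along each line lies below that of the Gaussian. This gives the sharp bound for straight lines in arbitrary directions. For curved filaments there is an error which is linear in the curvature, and a quadratic bending energy alone cannot absorb it. We show that the error is in fact a product of the curvature and of the local distance from a hexagonal array. It then remains to control that distance by the energy, uniformly in the volume. As in Theil's work on planar crystals \cite{Th}, we treat defects and elastic deformations separately. The new obstacle in three dimensions is that a bundle can be twisted about its axis with no bending and no strain, to first order. We control this twist with the saddle-splay null Lagrangian from the theory of liquid crystals.

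\subsection{Plan of the paper}
Section~\ref{sec:prel} fixes the notation, recalls the planar theorem and defines the defect $\Dc$ of a system of curves. In Section~\ref{sec:int} we express the energy through distances to tangent lines. Section~\ref{sec:1d} contains estimates for a single curve. Section~\ref{sec:rig} proves the rigidity estimate. Theorems~\ref{thm:main} and~\ref{thm:stiff} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:tubes} in Section~\ref{sec:tubes}.

\section{Notation and preliminaries}\label{sec:prel}

We parametrize $\Gamma$ by a Lipschitz map $\gamma:S\to\T$ with $|\gamma'|=1$, where $S$ is a finite disjoint union of circles. The lift is also written $\gamma:\widetilde S\to\R^3$. Here $\widetilde S$ is a union of lines and circles, and we identify $S$ with a fundamental domain in it. The intrinsic distance on $\widetilde S$ is $d$, and it is infinite between different components. The periodic measure $\mu$ on $\R^3$ is the image of arclength.

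Unless otherwise stated, $\ell\in(0,1]$ is fixed and
\begin{equation}\label{eq:standing}
|\Gamma|=|\T|,\qquad\text{every loop has length at least }\ell .
\end{equation}
Constants, including those implicit in $\lesssim$ and $O(\cdot)$, may depend on $\ell$. They never depend on $\T$ or $\Gamma$. Other dependences are stated or shown by subscripts.

We measure bending at unit scale by
\[
\beta(s)=\int_{-1}^1|\gamma'(s+u)-\gamma'(s)|^2\dd u,\qquad
\Bc=\int_S\beta\dd s,\qquad \Bc_r(y)=\int_{\gamma^{-1}(B_r(y))}\beta\dd s .
\]
If $I$ is a parameter interval of length $L\ge1$, comparing averages over overlapping unit intervals gives
\begin{equation}\label{eq:poinc}
\min_{|e|=1}\int_I|\gamma'-e|^2\le C_L\int_I\beta .
\end{equation}
The local density is $N=w*\mu$, where $w(x)=(1+|x|)^{-4}$. We have $w*w\lesssim w$ and
\begin{equation}\label{eq:N}
N(y+z)\le(1+|z|)^4N(y),\qquad|\nabla N|\le4N,\qquad\mu(B_r(y))\le(1+r)^4N(y).
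\end{equation}

\subsection{Radial kernels and the planar theorem}

We use $\hat k(\xi)=\int k(x)e^{-2\pi ix\cdot\xi}\dd x$, and identify radial functions with their profiles. For a radial Schwartz function $k$ on $\R^3$ let $Xk(v)=\int_\R k(v,z)\dd z$, $v\in\R^2$. The functions $\widehat{Xk}$ and $\hat k$ have the same profile. Hence $X$ is a topological isomorphism between the radial Schwartz spaces of $\R^3$ and $\R^2$. For periodic measures $\sigma,\sigma'$ put
\[
I_k(\sigma,\sigma')=\int_\T k*\sigma\dd\sigma',\qquad I_k(\sigma)=I_k(\sigma,\sigma)=|\T|\sum_\xi\hat k(\xi)|\hat\sigma(\xi)|^2 ,
\]
where $\hat\sigma(\xi)$ are the Fourier coefficients, so that $\hat\mu(0)=1$. The energy density of a hexagonal array and the excess of $\Gamma$ over it are
\[
h(k)=\sum_{v\in\Lambda}Xk(v)=\sum_{q\in\Lambda^*}\hat k(|q|),\qquad
\Delta_k=I_k(\mu)-h(k)|\T|,\qquad\Delta_t=\Delta_{g_t}.
\]
The dual lattice $\Lambda^*$ is a rotated copy of $\Lambda$.

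\begin{theorem}[{\cite[Lemma 6.2]{OAI}; see also \cite[Proposition 4.1]{FP}}]\label{thm:planar}
For every $t>0$ there is a real radial Schwartz function $f$ on $\R^2$ such that $f(v)\le e^{-\pi t|v|^2}$, with equality on $\Lambda\setminus\{0\}$, and $\hat f\ge0$, with equality on $\Lambda^*\setminus\{0\}$.
\end{theorem}

Since $Xg_t(v)=t^{-1/2}e^{-\pi t|v|^2}$, the function $f_t=t^{-1/2}X^{-1}f$ on $\R^3$ satisfies
\begin{equation}\label{eq:ft}
\hat f_t\ge0,\qquad F_t:=X(g_t-f_t)\ge0,\qquad h(g_t)=\hat f_t(0)+F_t(0).
\end{equation}
The last identity can be written as
\begin{equation}\label{eq:ft2}
\hat f_t(0)-Xf_t(0)=\sum_{v\in\Lambda\setminus\{0\}}Xg_t(v).
\end{equation}
As $Xf_t(0)\ge0$, it shows that $\hat f_t(0)>0$.

\begin{lemma}\label{lem:dense}
There is an absolute constant $N_1\ge2$ such that
$\int_{\T\cap\{N>N_1/2\}}N^2\dd y\lesssim I_{f_2}(\mu-1)$.
\end{lemma}

\begin{proof}
Take a Schwartz function $\omega_0\ge0$ of integral one, with $\hat\omega_0$ supported where $\hat f_2\ge\hat f_2(0)/2$. Since $w\lesssim w*\omega_0$, we have $N\le C(1+|u|)$ with $u=w*\omega_0*(\mu-1)$ and $C\ge1$. Let $N_1=4C$. Then $N\le2C|u|$ on $\{N>N_1/2\}$, and $\|u\|_{L^2(\T)}^2\lesssim I_{f_2}(\mu-1)$ by Plancherel's theorem.
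\end{proof}

\subsection{Distance from hexagonal arrays}

From now on an \emph{array} is a hexagonal array $P$ of density one. We identify it with its length measure and denote its direction by $\pm e_P$. Let $|\sigma|_{r,y}$ be the supremum of $\int\varphi\dd\sigma$ over $1$-Lipschitz functions $\varphi$ supported in $B_r(y)$. Define
\[
\delta(y)^2=\min_P\Big\{|\mu-P|_{4,y}^2+\int_{\gamma^{-1}(B_4(y))}\big(\dist(\gamma,P)^2+|\gamma'\wedge e_P|^2\big)\dd s\Big\}.
\]
Note that $\delta\lesssim1+N$. Choose a minimizer $P_y$, with direction $e_y$, measurably in $y$ and compatibly with the periodicity. Among the rigid motions $G$ with $G(P_y)=P_{y+z}$, choose in the same way one that minimizes $|DG-\mathrm{Id}|+|G(y)-y|$. Call it $G_{y,z}$, and call the minimum $\theta(y,z)$. Below, $\|\cdot\|_2$ is the norm of $L^2(\T)$.

\begin{lemma}\label{lem:frames}
We have $\|\theta(\cdot,z)\|_2\lesssim(1+|z|)^2\|\delta\|_2$. There is a function $\bar\delta$ with $\|\bar\delta\|_2\lesssim\|\delta\|_2$ such that
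\begin{equation}\label{eq:test}
\Big|\int\varphi(x-y)\dd(\mu-P_y)(x)\Big|\lesssim\bar\delta(y)\qquad\text{whenever }|\varphi|+|\nabla\varphi|\le(1+|x|)^{-10}.
\end{equation}
Moreover,
\begin{equation}\label{eq:dist}
\int_\T\int(1+|x-y|)^{-10}\dist(x,P_y)^2\dd\mu(x)\dd y\lesssim\|\delta\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
The arrays form a compact homogeneous manifold. The ball $B_3$ meets three mutually adjacent lines of any array. These lines determine the array, and an infinitesimal rigid motion tangent to all three is a translation along them. So finitely many test functions in $C_c^\infty(B_3)$ embed the manifold in a Euclidean space. Consequently any two arrays $P,P'$ differ by a rigid motion $G$ with $|DG-\mathrm{Id}|+|G(0)|\lesssim|P-P'|_{3,0}$. This gives $\theta(y,z)\lesssim\delta(y)+\delta(y+z)$ for $|z|\le1$. Composing $M=\lceil|z|\rceil$ such motions, we get in general
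\[
\theta(y,z)\lesssim(1+|z|)\sum_{j=0}^M\delta(y+jz/M),
\]
and the first claim follows.

The motion $G_{y,z}$ displaces a point $x$ by at most $(1+|x-y|)\theta(y,z)$. Hence
\[
|\mu-P_y|_{4,y+z}\lesssim\Theta(y,z):=\delta(y+z)+(1+|z|)\theta(y,z),\qquad
\|\Theta(\cdot,z)\|_2\lesssim(1+|z|)^3\|\delta\|_2 .
\]
A partition of unity gives \eqref{eq:test} with $\bar\delta(y)=\int(1+|z|)^{-10}\Theta(y,z)\dd z$.

On $B_1(y+z)$ we have $\dist(\cdot,P_y)\lesssim\dist(\cdot,P_{y+z})+\min\{1,\Theta(y,z)\}$, and this ball has mass $\mu(B_1(y+z))\lesssim1+\delta(y+z)$. So the integral of $\dist(\cdot,P_y)^2\dd\mu$ over it is $O(\Theta(y,z)^2)$. This gives \eqref{eq:dist}.
\end{proof}

The next definition involves a large absolute constant $R$, fixed in Section~\ref{sub:twist}, and a small $\eps_0$, fixed in Section~\ref{sub:concl}. Until then we assume that $\eps_0$ is small in terms of $R$ and $\ell$. Constants do not depend on $\eps_0$ unless we say so.

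\begin{definition}\label{def:reg}
A point $y$ is \emph{regular} if $N\le N_1$ on $B_{4R}(y)$ and there is an array $P$ with the following property. To the lines $L$ of $P$ meeting $B_{R+1}(y)$ there correspond pairwise disjoint arcs of length $4R$ in $\widetilde S$, which cover $\gamma^{-1}(B_R(y))$. On the arc corresponding to $L$, the map $\gamma$ is within $\eps_0$, in $W^{1,2}$ and in $L^\infty$, of a unit speed parametrization of the segment of $L$ of length $4R$ centred at the point nearest to $y$.
\end{definition}

We set
\[
\Zc=\int_{\{y\in\T\text{ not regular}\}}(1+N)^2\dd y,\qquad\Dc=\|\delta\|_2^2+\Bc+\Zc .
\]
If $\Dc=0$, then the curves are straight and $\mu$ is the length measure of one array. In that case $\widetilde\Gamma$ is a hexagonal array.

We will often estimate an integral over $S$ by averaging over $y\in B_1(\gamma(s))$ and exchanging the integrals. For example, by \eqref{eq:N} this gives
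\begin{equation}\label{eq:densemu}
\int_{\T\cap\{N>16N_1\}}N\dd\mu\lesssim\int_{\T\cap\{N>N_1\}}N^2\dd y\le\Zc .
\end{equation}

\section{An integral geometric formulation}\label{sec:int}

The potential of a straight line at distance $r$ is $Xk(r)$. In this section we prove a substitute for this fact for curved filaments.

Fix a smooth even function $\eta\ge0$ of integral one, supported in $(-\ell/2,\ell/2)$. Let $m=\eta*\gamma'$ and $n=m/|m|$, with $n=\gamma'$ where $m=0$. Then
\begin{equation}\label{eq:mn}
|m-\gamma'|+|n-\gamma'|+|m'|\lesssim\sqrt\beta,\qquad|n'|\lesssim\sqrt\beta\quad\text{where }|m|\ge1/4 .
\end{equation}
For a radial function $F\ge0$ on $\R^2$, define the transversal energy
\[
\Tc[F]=\iint\eta\big(x\cdot n(s)\big)\,F\big(|x\wedge n(s)|\big)\dd s'\dd s,\qquad x=\gamma(s')-\gamma(s).
\]
The integral is over the pairs $(s,s')\in S\times\widetilde S$ such that $d(s,s')\ge\ell/2$, $|m(s)|\ge1/2$, and $N\le N_1$ at both $\gamma(s)$ and $\gamma(s')$. Put
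\[
\Sc_t=I_{f_t}(\mu-1)+\Tc[F_t].
\]
Both terms are nonnegative by \eqref{eq:ft}.

\begin{proposition}\label{prop:int}
{\rm(a)} If $k$ is a radial Schwartz function with $Xk\ge0$, then
\[
I_k(\mu)\ge Xk(0)|\T|+\Tc[Xk]-\Dc-C_k(\Bc+\Zc).
\]
{\rm(b)} For every $t>0$ there is $c_t>0$ such that, for every $\eps>0$,
\[
\Delta_t\ge c_t\Sc_t-\eps\Dc-C_{t,\eps}\Bc .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: removal of the dense and the strongly bent parts.}
Let $0<\eps<1$. Choose a smooth compactly supported function $\chi_\eps:[0,\infty)\to[0,1]$ equal to one on $[0,16N_1/\eps]$, with $|r\chi_\eps'(r)|\le\eps$. Let $\chi_0:[0,1]\to[0,1]$ be smooth, zero on $[0,1/4]$ and one on $[1/2,1]$. Put
\[
\psi(s)=\chi_0(|m(s)|)\,\chi_\eps(N(\gamma(s))).
\]
Let $\mu_1$ be the image of $\psi\dd s$ and let $\mu_2=\mu-\mu_1$. By \eqref{eq:mn}, $1-\chi_0(|m|)\lesssim\beta$. Together with \eqref{eq:densemu} this gives
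\begin{equation}\label{eq:mu2}
\mu_2(\T)\lesssim\Bc+\eps\Zc,\qquad\|w*\mu_2\|_2^2\lesssim\int_\T N\dd\mu_2\lesssim\Bc+\Zc .
\end{equation}
Let $S_\eps=\{s:\chi_\eps(N(\gamma(s)))>0\}$. By \eqref{eq:N} and \eqref{eq:mn},
\begin{equation}\label{eq:psi}
|\psi'|\lesssim\sqrt\beta\,\mathbf 1_{S_\eps}+\eps\,\mathbf 1_{\{N\circ\gamma>16N_1\}} .
\end{equation}
We claim that, if $Xk\ge0$, then
\begin{equation}\label{eq:claim}
I_k(\mu_1)\ge Xk(0)|\T|+\Tc[Xk]-C_k\eps\Dc-C_{k,\eps}\Bc .
\end{equation}

\textbf{Step 2: integration by parts along the curves.}
For a unit vector $e$ let
\[
H(x,e)=k(x)-\eta(x\cdot e)Xk(|x\wedge e|),\qquad\Psi(x,e)=\int_{-\infty}^0H(x+ze,e)\dd z .
\]
The integral of $H(\cdot,e)$ over any line parallel to $e$ vanishes. Hence $\Psi$ is smooth, all its derivatives decay rapidly in $x$, and $e\cdot\nabla_x\Psi=H$. Moreover $\Psi$ is odd in the variable $x\cdot e$, and invariant under simultaneous rotations of $x$ and $e$. Define
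\[
(U,A_1,A_2)(s)=\int(\Psi,\nabla_x\Psi,\nabla_e\Psi)\big(x-\gamma(s),n(s)\big)\dd\mu_1(x),
\]
where $\nabla_e$ is the gradient on the sphere. Then $U'=-\gamma'\cdot A_1+n'\cdot A_2$ where $m\ne0$. The identity $\int_S(\psi U)'=0$ becomes
\begin{equation}\label{eq:ibp}
\int_S\psi\int H(x-\gamma,n)\dd\mu_1(x)\dd s=\int_S\big[\psi\,(n-\gamma')\cdot A_1+\psi\,n'\cdot A_2+\psi'U\big]\dd s .
\end{equation}

Suppose that $\mu_1$ is replaced by an array containing the line $\gamma(s)+\R n(s)$. Then $U=0$ by oddness, and $n\cdot A_1=0$ because the array is invariant along $n$. The vector $A_2$ and the other components of $A_1$ vanish because the array is invariant under the half-turn about that line.

To use this, fix $y\in B_1(\gamma(s))$. Replace $\mu_1$ by $\mu$, then $\mu$ by $P_y$ using \eqref{eq:test}, and finally move $(\gamma(s),n(s))$ onto a line of $P_y$. We obtain
\[
|U|+|A_1|+|A_2|\le C_k\big[w*\mu_2(y)+\bar\delta(y)+\dist(\gamma,P_y)+|\gamma'\wedge e_y|+\sqrt\beta\,\big].
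\]
Any unit ball meeting $\gamma(S_\eps)$ has mass at most $C_\eps$. Averaging over $y$ and using \eqref{eq:mu2}, we find
\[
\int_{S_\eps}\big(|U|+|A_1|+|A_2|\big)^2\le C_{k,\eps}\Dc .
\]
Also $|U|\le C_kN(\gamma)$. By \eqref{eq:mn}, \eqref{eq:psi} and \eqref{eq:densemu}, the modulus of \eqref{eq:ibp} is therefore at most
\[
C_{k,\eps}\sqrt{\Bc\Dc}+C_k\eps\Zc\le C_k\eps\Dc+C_{k,\eps}\Bc .
\]

\textbf{Step 3: the diagonal.}
Up to this error, $I_k(\mu_1)$ equals
\[
\int_S\int_{\widetilde S}\psi(s)\psi(s')\,\eta(x\cdot n(s))\,Xk(|x\wedge n(s)|)\dd s'\dd s,\qquad x=\gamma(s')-\gamma(s).
\]
The integrand is nonnegative. On the pairs in the definition of $\Tc$ we have $\psi(s)=1$ and $1-\psi(s')\lesssim\beta(s')$. Since $N(\gamma(s'))\le N_1$ there, these pairs contribute at least $\Tc[Xk]-C_k\Bc$. For $s'=s+u$ with $|u|<\ell/2$, the identity $1-n\cdot\gamma'=|n-\gamma'|^2/2$ gives
\[
|x\cdot n(s)-u|+|x\wedge n(s)|^2\lesssim\beta(s).
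\]
So these pairs contribute $Xk(0)|\T|+O_k(\Bc+\mu_2(\T))$. This proves \eqref{eq:claim}.

\textbf{Step 4: conclusion.}
We have $|I_k(\mu)-I_k(\mu_1)|\le C_k\int_\T N\dd\mu_2$. So (a) follows from \eqref{eq:claim} and \eqref{eq:mu2}, with $\eps$ small in terms of $k$.

For (b), the positivity of $g_t$ gives
\[
I_{g_t}(\mu)\ge I_{g_t-f_t}(\mu_1)+I_{f_t}(\mu_1)+I_{g_t}(\mu_2).
\]
Furthermore $I_{f_t}(\mu_1)=I_{f_t}(\mu_1-1)+\hat f_t(0)\big(|\T|-2\mu_2(\T)\big)$. By \eqref{eq:claim}, \eqref{eq:ft} and \eqref{eq:mu2},
\[
\Delta_t\ge\Tc[F_t]+I_{f_t}(\mu_1-1)+I_{g_t}(\mu_2)-C_t\eps\Dc-C_{t,\eps}\Bc .
\]
Since $\hat f_t\ge0$, we have $I_{f_t}(\mu-1)\le2I_{f_t}(\mu_1-1)+2I_{f_t}(\mu_2)$. Since $\mu_2\ge0$, Young's inequality gives
\[
I_{f_t}(\mu_2)\le C_t\int_\T\mu_2(B_1(y))^2\dd y\le C_t'\,I_{g_t}(\mu_2).
\]
Renaming $\eps$, we obtain (b).
\end{proof}

\section{One dimensional estimates}\label{sec:1d}

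Self-repulsion makes a curve stiff. In polymer physics this is the effect described by Odijk \cite{Od} and by Skolnick and Fixman \cite{SF}. We need a version valid for all Lipschitz curves. Write $c_u(s)=|\gamma(s+u)-\gamma(s)|$ for the chord length, computed on the lift.

\begin{lemma}\label{lem:chord}
Let $S_0$ be a component of $S$, of length $L$. For $|u|\le1$,
\[
\int_{S_0}(u^2-c_u^2)\dd s\gtrsim u^4\int_{S_0}\beta\dd s .
\]
If $S_0$ is a loop and $L\ge1$, the left side is also $\gtrsim u^4/L$. If $\gamma\in W^{2,2}$, it is at most $u^4\int_{S_0}|\kappa|^2$ for every $u$, and $\Bc\lesssim\int_S|\kappa|^2$. The constants are absolute.
\end{lemma}

\begin{proof}
Expand $\gamma'(s)=\sum_\xi\gamma_\xi e^{i\xi s}$ over $\xi\in(2\pi/L)\Z$. Then $\sum|\gamma_\xi|^2=1$ and
\[
\int_{S_0}(u^2-c_u^2)=Lu^2\sum_\xi|\gamma_\xi|^2\Big(1-\frac{\sin^2(u\xi/2)}{(u\xi/2)^2}\Big),\qquad
\int_{S_0}\beta\lesssim L\sum_\xi|\gamma_\xi|^2\min\{\xi^2,1\}.
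\]
The bracket is at most $u^2\xi^2$, and for $|u|\le1$ it is $\gtrsim u^2\min\{\xi^2,1\}$. For a loop, $\gamma_0=0$.
\end{proof}

Fix a smooth radial nonincreasing cutoff $\chi$, equal to one on $B_{\ell/4}$ and supported in $B_{\ell/2}$.

\begin{lemma}\label{lem:core}
For $t\ge1$ we have $\Delta_{\chi g_t}\gtrsim t^{-3/2}\Bc$.
\end{lemma}

\begin{proof}
Since $\ell/2<a$, we have $h(\chi g_t)=\int_\R\chi g_t$. In $I_{\chi g_t}(\mu)$ keep only the pairs with $d(s,s')<\ell/2$. As $c_u\le|u|$, monotonicity of $\chi$ and convexity of the exponential give
\[
\Delta_{\chi g_t}\ge\int_\R\chi(u)\,\pi te^{-\pi tu^2}\int_S(u^2-c_u^2)\dd s\dd u
\gtrsim\Bc\,t\int_0^{\ell/4}u^4e^{-\pi tu^2}\dd u\gtrsim t^{-3/2}\Bc .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:loop}
Let $K$ be as in \eqref{eq:F}, with $p>3$. There are $\ell_0\ge2$ and $c>0$, depending on $p$, such that the interaction of a loop of length $L\ge\ell_0$ with itself is at least $(J_c+cL^{-2})L$.
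\end{lemma}

\begin{proof}
We have $K(c_u)\ge K(u)$ for all $u$, and $K(c_u)-K(u)\ge c_p(u^2-c_u^2)$ for $|u|\le1$. By Lemma~\ref{lem:chord},
\[
\frac1L\int_0^L\int_{-L/2}^{L/2}K(c_u)\dd u\dd s\ge J_c-C_pL^{1-p}+c_p'L^{-2}.
\]
Since $p>3$, the last term dominates the second for large $L$.
\end{proof}

\section{A rigidity result}\label{sec:rig}

The goal of this section is to show that the bending and finitely many Gaussian energies control the defect.

\begin{theorem}\label{thm:rig}
One can choose $\eps_0$, positive numbers $t_0,\dots,t_M$ and $\alpha_0,\dots,\alpha_M$, and a constant $C$, all depending only on $\ell$, so that
\[
\Dc\le\sum_{j=0}^M\alpha_j\Delta_{t_j}+C\Bc
\]
for every torus and every $\Gamma$ satisfying \eqref{eq:standing}.
\end{theorem}

The proof has four parts.
\begin{itemize}
\item[(i)] For every Schwartz kernel, the excess $\Delta_k$ is of second order in $\delta$.
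\item[(ii)] The quantities $\Sc_t$ and $\Bc$ control the set of irregular points.
\item[(iii)] On the regular set, $\delta$ is controlled by the bending and by the distances between neighbouring filaments.
\item[(iv)] A narrow Gaussian controls those distances.
\end{itemize}

\subsection{(i) The excess is of second order}

\begin{proposition}\label{prop:second}
There is a continuous seminorm $\|\cdot\|_*$ on the Schwartz space, independent of $\eps_0$, such that $|\Delta_k|\le\|k\|_*\Dc$ for every radial Schwartz function $k$.
\end{proposition}

\begin{proof}
In this proof, every constant depending on $k$ is bounded by a fixed Schwartz seminorm of $k$. Let $\omega$ be a real radial Schwartz function of integral one, with $\hat\omega$ supported in $B_{a/4}$. Put $\omega_y=\omega(\cdot-y)$. By Poisson summation, $\int\omega_y\dd P=1$ for every array $P$. Define the periodic signed measures
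\[
\bar\mu=\int_{\R^3}\omega_yP_y\dd y,\qquad\sigma=\mu-\bar\mu=\int_{\R^3}\omega_y(\mu-P_y)\dd y .
\]

\textbf{Step 1: $I_k(\mu)=I_k(\bar\mu)+O_k(\Dc)$.}
Applying \eqref{eq:test} in each of the two variables gives
\[
|I_k(\sigma)|\le C_k\int_\T\int_{\R^3}w(y-y')\bar\delta(y)\bar\delta(y')\dd y'\dd y\le C_k\Dc .
\]
Next, $I_k(\bar\mu,\sigma)=\int_\T\int\omega_y\,(k*\bar\mu)\dd(\mu-P_y)\dd y$, and
\[
k*\bar\mu=k*P_y+\int k*\big(\omega_{y+z}(P_{y+z}-P_y)\big)\dd z .
\]
The last integrand and its gradient are bounded at $x$ by $C_k(1+|z|)\theta(y,z)(1+|x-y-z|)^{-20}$. By Lemma~\ref{lem:frames}, its contribution is $O_k(\Dc)$. The function $k*P_y$ equals $h(k)$ on $P_y$, and its gradient vanishes there by symmetry. So $|k*P_y-h(k)|\le C_k\dist(\cdot,P_y)^2$. By \eqref{eq:dist},
\[
I_k(\bar\mu,\sigma)=h(k)\big(|\Gamma|-|\T|\big)+O_k(\Dc)=O_k(\Dc).
\]

\textbf{Step 2: decomposition into shells.}
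Write $P_y=\sum_{q\in Q_y}E_{y,q}$, where $Q_y\subset e_y^\perp$ is a copy of $\Lambda^*$, and $E_{y,q}(x)=e^{2\pi iq\cdot(x-x_y)}$ with $x_y\in P_y$. For each length $r$ of a vector of $\Lambda^*$, let $n_r$ be the number of vectors of that length, and put
\[
u_r=\int\omega_y\sum_{q\in Q_y,\ |q|=r}E_{y,q}\dd y .
\]
These functions are real and periodic, $\bar\mu=\sum_ru_r$ as distributions, and $u_0=1$. The spectrum of $u_r$ lies in $\{||\xi|-r|\le a/4\}$.

The quantity $I_k(u_r,u_{r'})$ is an integral, over $y\in\T$ and $z\in\R^3$, of the Hermitian pairings of $\omega_yE_{y,q}$ with $k*(\omega_{y+z}E_{y+z,q'})$. Such a pairing vanishes unless $|q-q'|\le a/2$. It decays faster than any power of $|z|$ and of $|q|$. Let $O=DG_{y,z}$, so that $Q_{y+z}=OQ_y$. If $q'\ne Oq$ and $|q-q'|\le a/2$, then $|Oq-q|\ge a/2$, and hence
\begin{equation}\label{eq:off}
1\lesssim|q|^2\theta(y,z)^2 .
\end{equation}
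By Lemma~\ref{lem:frames}, all terms with $q'\ne Oq$ together contribute $O_k(\Dc)$. These include all terms with $r\ne r'$. Thus
\[
I_k(\bar\mu)=\sum_rI_k(u_r)+O_k(\Dc).
\]

Let $L_r$ be the differential operator with symbol $|\xi|^2-r^2$. For $r>0$, Taylor's formula in the variable $|\xi|^2$ gives, for any fixed $A$,
\begin{equation}\label{eq:taylor}
I_k(u_r)=\hat k(r)\|u_r\|_2^2+\frac{\hat k'(r)}{2r}\int_\T u_rL_ru_r+O_k\big(r^{-A}\|L_ru_r\|_2^2\big).
\end{equation}

\textbf{Step 3: the linear term is the same for all shells.}
We claim that there is a number $\Mc$, depending on $\Gamma$ but not on $r$ or $k$, such that
\begin{equation}\label{eq:three}
\|u_r\|_2^2=n_r|\T|+O(r^{C}\Dc),\quad
\int_\T u_rL_ru_r=n_rr^2\Mc+O(r^C\Dc),\quad
\|L_ru_r\|_2^2=O(r^C\Dc).
\end{equation}
For $|q|=r$ we have $L_r(\omega_yE_{y,q})=E_{y,q}D_q\omega_y$, where
\[
D_q=-\frac1{4\pi^2}\nabla^2-\frac i\pi\,q\cdot\nabla
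\]
and $\nabla^2$ is the Laplacian. Note that $\int D_q\omega_y\dd y=0$. So the integral defining $L_ru_r(x)$ vanishes if each $P_y$ is replaced by $P_x$. It follows that $|L_ru_r(x)|\lesssim r^C\int(1+|z|)^{-10}\theta(x,z)\dd z$, which gives the third estimate.

For the other two, expand into pairings as in Step 2 and discard those with $q'\ne Oq$ by \eqref{eq:off}. Put $V(x)=G_{y,z}^{-1}(x)-x$. Then $|V(x)|\le(1+|x-y|)\theta(y,z)$ and
\[
\overline{E_{y,q}}\,E_{y+z,Oq}=e^{2\pi iq\cdot V}.
\]
Pairing $q$ with $-q$, we are left to integrate over $x\in\R^3$, $z\in\R^3$ and $y\in\T$ the two expressions
\begin{gather*}
\sum_{|q|=r}\omega_y\,\omega_{y+z}\cos(2\pi q\cdot V),\\
\sum_{|q|=r}\omega_y\Big[-\frac{\cos(2\pi q\cdot V)}{4\pi^2}\nabla^2\omega_{y+z}+\frac{\sin(2\pi q\cdot V)}\pi\,Oq\cdot\nabla\omega_{y+z}\Big].
\end{gather*}
Replace the cosine by one, the sine by its argument, and $Oq$ by $q$. The errors are quadratic in $\theta$, and they integrate to $O(r^C\Dc)$. The first expression then gives $n_r|\T|$. The term with $\nabla^2\omega_{y+z}$ integrates to zero in $z$. By sixfold symmetry, $\sum_{|q|=r}q\otimes q=\frac12n_rr^2\Pi_y$, where $\Pi_y$ is the projection onto $e_y^\perp$. So \eqref{eq:three} holds with
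\[
\Mc=\int_\T\iint\omega_y\,\Pi_yV\cdot\nabla\omega_{y+z}\dd x\dd z\dd y .
\]
Summing \eqref{eq:taylor} over $r$, we conclude that
\begin{equation}\label{eq:lin}
\Delta_k=\frac\Mc2\sum_{q\in\Lambda^*}|q|\,\hat k'(|q|)+O_k(\Dc).
\end{equation}

\textbf{Step 4: $\Mc=O(\Dc)$.}
Apply \eqref{eq:lin} to a fixed smooth radial $k$ supported in $B_{\ell/4}$, with $Xk(0)=1$. By Poisson summation, $\sum_q\hat k(\lambda|q|)=\lambda^{-2}$ for $\lambda$ near one. Hence $h(k)=1$ and $\Delta_k=-\Mc+O(\Dc)$.

Now let $\gamma(s)\in B_1(y)$. If $y$ is regular, only the parameters $s+u$ with $|u|<\ell/2$ contribute to $k*\mu(\gamma(s))$. Since $c_u(s)=|u|+O(\beta(s))$, we get $k*\mu(\gamma(s))=1+O(\beta(s))$. If $y$ is not regular, we use $|k*\mu(\gamma(s))-1|\lesssim1+N(y)$. Averaging over $y$ gives $|\Delta_k|\lesssim\Bc+\Zc$. Therefore $\Mc=O(\Dc)$, and \eqref{eq:lin} proves the proposition.
\end{proof}

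\subsection{(ii) The cost of irregular points}

Let $t_j=1+1/j$ for $j\ge1$.

\begin{proposition}\label{prop:irr}
For every $\eps_0$ there are $M$ and $C$, depending on $\eps_0$ and $\ell$, such that
$\Zc\le C\big(\Bc+\sum_{j=1}^M\Sc_{t_j}\big)$.
\end{proposition}

\begin{proof}
Let $\Tc_{j,M}(y)$ be the part of $\Tc[F_{t_j}]$, taken on the lift, which comes from $\gamma(s)\in B_M(y)$. Put
\[
Z_M(y)=\Bc_M(y)+\big|\{N>N_1/2\}\cap B_M(y)\big|+\sum_{j=1}^M\Big(\Tc_{j,M}(y)+\int_{B_M(y)}|f_{t_j}*(\mu-1)|^2\Big).
\]
We have $\|f_t*(\mu-1)\|_2^2\le\|\hat f_t\|_\infty I_{f_t}(\mu-1)$. With Lemma~\ref{lem:dense}, this gives
$\int_\T Z_M\le C_M(\Bc+\sum_{j\le M}\Sc_{t_j})$. The same lemma controls the part of $\Zc$ where $N>N_1/2$. So it suffices to find $M$ such that $y$ is regular whenever $Z_M(y)<1/M$.

Suppose that there is no such $M$. Then there are systems $\Gamma_M$, on possibly different tori, for which $0$ is not regular and $Z_M(0)<1/M$.

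\textbf{Step 1: convergence to straight lines.}
By \eqref{eq:N}, on every fixed ball we have $N\le N_1$ for large $M$. Fix $r$. By \eqref{eq:poinc}, on an interval of any fixed length around a point of $\gamma^{-1}(B_r)$, the curve is arbitrarily close in $W^{1,2}$ to a unit speed segment when $M$ is large. So two points of $\gamma^{-1}(B_r)$ either have intrinsic distance at most $2r+1$, or have intrinsic distance tending to infinity. The number of the resulting classes is bounded, because $\mu(B_{r+1})$ is.

A diagonal argument gives a subsequence and a locally finite family $\mathfrak L$ of lines, possibly repeated, with the following property. In each ball, $\widetilde\Gamma_M$ eventually consists of disjoint arcs of $\widetilde S$ converging in $W^{1,2}$ to the members of $\mathfrak L$. As $N(0)\le N_1$, integrals of Schwartz functions pass to the limit, and $\mathfrak L$ has polynomial growth.

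\textbf{Step 2: identification of the limit.}
The last two terms of $Z_M(0)$ tend to zero. So for every $j$,
\begin{gather*}
\sum_{L\in\mathfrak L}Xf_{t_j}(\dist(x,L))=\hat f_{t_j}(0)\qquad\text{for all }x\in\R^3,\\
F_{t_j}(\dist(x,L))=0\qquad\text{for distinct members $L,L'$ of $\mathfrak L$ and all }x\in L'.
\end{gather*}
The first identity shows that $\mathfrak L$ is not empty. Combining both with \eqref{eq:ft2}, we find for $x\in L'$ and $t=t_j$ that
\[
\sum_{L\ne L'}e^{-\pi t\dist(x,L)^2}=\sum_{v\in\Lambda\setminus\{0\}}e^{-\pi t|v|^2}.
\]
By analyticity this holds for all $t>0$. By uniqueness of the Laplace transform, the distances from $x$ to the other lines are exactly the numbers $|v|$, $v\in\Lambda\setminus\{0\}$, with multiplicity.

In particular, the continuous function $\dist(\cdot,L)$ takes values in a discrete set on $L'$. So it is constant, and all lines are parallel. In a cross section, each point has six neighbours at distance $a$ and none closer. These neighbours must form a regular hexagon. The cross section thus contains a congruent copy of $\Lambda$, and there is no room for other points. Hence $\mathfrak L$ is an array, and $0$ is regular for large $M$. This is a contradiction.
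\end{proof}

\subsection{(iii) Control of the twist}\label{sub:twist}

Let $\varpi=R_1^{-3}\varpi_0(\cdot/R_1)$, where $\varpi_0\ge0$ is smooth, radial, supported in $B_1$ and of integral one. For $x\in\R^2$ put
\[
\Sigma(x)=\sum_{v\in\Lambda}X\varpi(x-v),\qquad Y(x)=\Sigma(x)^{-1}\sum_{v\in\Lambda}X\varpi(x-v)\,v .
\]
By Poisson summation, $\Sigma\to1$ and $\nabla Y\to\mathrm{Id}$ uniformly as $R_1\to\infty$. Fix $R_1\ge10$ so that $\Sigma\ge3/4$ and $\det\nabla Y\ge1/2$, and set $R=20R_1$. Define the strain
\[
\Ec=\Tc[F_*],\qquad F_*(v)=(|v|-a)^2\,\mathbf 1_{\{||v|-a|\le\sqrt{\eps_0}\}} .
\]

\begin{proposition}\label{prop:twist}
We have $\Dc\lesssim\Ec+\Bc+\Zc$, with a constant independent of $\eps_0$.
\end{proposition}

\begin{proof}
Since $\delta\lesssim1+N$, we only have to estimate the integral of $\delta^2$ over the regular points. Let $y$ be regular. Put $\mathsf b=\Bc_{4R}(y)$, and let $\mathsf e$ be the part of $\Ec$ coming from $\gamma(s)\in B_R(y)$. The integrals of $\mathsf b$ and $\mathsf e$ over $\T$ are $O(\Bc)$ and $O(\Ec)$.

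\textbf{Step 1: rigidity up to a twist.}
Label the lines of the array in Definition~\ref{def:reg} by $\Lambda$, with $0$ nearest to $y$. Let $\Lambda'$ be the set of lattice points in a regular hexagon centred at $0$, which is a union of lattice triangles and has side between $R/3$ and $R/2$. By \eqref{eq:poinc}, the arc labelled $v\in\Lambda'$ is within $C\min\{\sqrt{\mathsf b},\eps_0\}$, in $W^{1,2}$, of a unit speed segment of a line $L_v$. Choose orthonormal coordinates, with $|y|\le1$, in which
\[
L_v=\{(v+u_v+z\vartheta_v,\,z):z\in\R\},\qquad u_0=\vartheta_0=0,\qquad u_{v_1}\parallel v_1,
\]
where $v_1$ is a fixed neighbour of $0$. We can do so with
\[
\lambda^2:=\sum_{v\in\Lambda'}\big(|u_v|^2+|\vartheta_v|^2\big)\lesssim\eps_0^2 .
\]
Testing the definition of $\delta$ with $\Lambda\times\R$ gives
\begin{equation}\label{eq:dl}
\delta(y)^2\lesssim\lambda^2+\mathsf b .
\end{equation}

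Let $v,v'\in\Lambda'$ be neighbours. Take $s'$ on the arc $v'$, at height $z\in[-1,1]$, and put $x=\gamma(s')-\gamma(s)$. For $s$ on the arc $v$ at height in $[-2,2]$,
\[
|x\wedge n(s)|=a+\frac{v'-v}a\cdot\big(u_{v'}-u_v+z(\vartheta_{v'}-\vartheta_v)\big)+O(\lambda^2+\sqrt{\mathsf b}).
\]
This distance is also $a+O(\eps_0)$. Hence these pairs are counted in $\mathsf e$. The integral of $\eta(x\cdot n(s))$ over these $s$ is at least $1/2$. Integrating in $z$, we get
\[
|(v'-v)\cdot(u_{v'}-u_v)|^2+|(v'-v)\cdot(\vartheta_{v'}-\vartheta_v)|^2\lesssim\varkappa^2:=\mathsf e+\mathsf b+\lambda^4 .
\]
A field on $\Lambda'$ which stretches no edge to first order is an infinitesimal rigid motion on each triangle, and hence on all of $\Lambda'$. By finite-dimensional linear algebra and our normalization, there is a number $\Omega$ with $|\Omega|\lesssim\lambda$ such that
\begin{equation}\label{eq:twist}
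|u_v|+|\vartheta_v-\Omega v^\perp|\lesssim\varkappa\qquad\text{for all }v\in\Lambda'.
\end{equation}
Here $v^\perp$ is $v$ rotated by a right angle. The number $\Omega$ is the twist of the bundle, and $\lambda^2\lesssim\Omega^2+\varkappa^2$.

\textbf{Step 2: a null Lagrangian.}
Let $\boldsymbol\mu$ be the matrix-valued measure which is the image of $\gamma'\otimes\gamma'\dd s$. Choose a smooth function $\iota$ on $[0,\infty)$ with $\iota(r)=1/r$ for $r\ge1/2$. Define the smooth periodic fields
\[
Q=\iota(\varpi*\mu)\;\varpi*\boldsymbol\mu,\qquad
\Nc=\sum_{i,j,k}\big(\partial_iQ_{ik}\,\partial_jQ_{jk}-\partial_jQ_{ik}\,\partial_iQ_{jk}\big).
\]
The scalar $\Nc$ does not depend on the choice of orthonormal coordinates. Integration by parts gives $\int_\T\Nc=0$. Since $|\nabla Q|\lesssim N$, it follows that
\begin{equation}\label{eq:null}
\Big|\int_{\{y\in\T\text{ regular}\}}\Nc\Big|\lesssim\Zc .
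\end{equation}

We compute $\Nc$ at our regular point. Replacing the arcs by the lines $L_v$ changes $\nabla Q(y)$ by $O(\sqrt{\mathsf b})$. After this replacement, $Q$ is near $y$ a weighted average of the constant matrices
\[
e_3\otimes e_3+e_3\otimes\vartheta_v+\vartheta_v\otimes e_3+O(\lambda^2).
\]
The weights sum to one, and are $O(\lambda)$-close in $C^1$ to $X\varpi(\cdot-v)/\Sigma$. By \eqref{eq:twist},
\[
\nabla Q(y)=\Omega\,\nabla\big(e_3\otimes Y^\perp+Y^\perp\otimes e_3\big)(y)+O(\varkappa),
\]
where $Y$ is regarded as independent of $x_3$. Only the third column of the main term contributes to $\Nc$. We obtain
\[
\Nc(y)=2\Omega^2\det\nabla Y(y)+O(\lambda\varkappa+\varkappa^2)\ge\Omega^2-C(\lambda\varkappa+\varkappa^2).
\]
Combine this with $\lambda^2\lesssim\Omega^2+\varkappa^2$. Use Young's inequality on $\lambda\varkappa$, and absorb $\lambda^4\lesssim\eps_0^2\lambda^2$. This yields
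\[
\lambda^2\le C_1\Nc(y)+C_2(\mathsf e+\mathsf b)
\]
with fixed positive constants $C_1,C_2$. Now integrate over the regular points and use \eqref{eq:dl} and \eqref{eq:null}.
\end{proof}

\subsection{(iv) Proof of the rigidity estimate}\label{sub:concl}

\begin{proof}[Proof of Theorem~\ref{thm:rig}]
Let $t_0=\eps_0^{-1/2}\ge1$ and $\xi(v)=\pi t_0(|v|^2-a^2)$. Then $e^{-\xi}=A_0\,Xg_{t_0}$, with $A_0=\sqrt{t_0}\,e^{\pi t_0a^2}$. Fix smooth radial cutoffs $\chi_1,\chi_2$ on $\R^2$ with values in $[0,1]$, such that
\begin{itemize}
\item $\chi_1=1$ for $||v|-a|\le a/4$, and $\chi_1=0$ for $||v|-a|\ge a/2$;
\item $\chi_2=0$ for $|v|\le3a/2$, and $\chi_2=1$ for $|v|\ge8a/5$.
\end{itemize}
Write $e^{-\xi}=Xk_1+Xk_2$, where
\[
Xk_1=(1-\xi)\chi_1+e^{-\xi}\chi_2 .
\]
Every Schwartz seminorm of $Xk_1$ is $O(t_0)$. By Proposition~\ref{prop:second}, $|\Delta_{k_1}|\le Ct_0\Dc$.

The function $Xk_2$ is nonnegative. It vanishes on $\Lambda\setminus\{0\}$, since the second shell has radius $\sqrt3a>8a/5$. So $h(k_2)=Xk_2(0)$. The inequalities $e^{-\xi}-1+\xi\ge\frac13\min\{\xi^2,|\xi|\}$ and $|\xi|\ge t_0||v|-a|$ give $Xk_2\ge\frac13t_0^2F_*$. By Propositions~\ref{prop:int}(a) and~\ref{prop:twist},
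\[
A_0\Delta_{t_0}=\Delta_{k_1}+\Delta_{k_2}\ge(ct_0^2-Ct_0-1)\Dc-C_{\eps_0}(\Bc+\Zc),
\]
where $c$ and $C$ do not depend on $\eps_0$. We now fix $\eps_0$ so small that $ct_0^2-Ct_0-1\ge2$.

By Propositions~\ref{prop:irr} and~\ref{prop:int}(b), there are $\alpha_1,\dots,\alpha_M>0$ such that, for every $\eps>0$,
\[
C_{\eps_0}\Zc\le\sum_{j=1}^M\alpha_j(\Delta_{t_j}+\eps\Dc)+C_\eps\Bc .
\]
Choose $\eps=1/\sum_{j=1}^M\alpha_j$ and $\alpha_0=A_0$, and combine the last two inequalities.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:stiff}}\label{sec:proof}

We first make Proposition~\ref{prop:int}(b) uniform in $t$. Let $\tilde\chi:\R^3\to[0,1]$ be smooth and radial, zero on $B_{a/2}$ and one outside $B_{3a/4}$. Define $\tilde g_t$ to have Fourier transform $\tilde\chi\hat g_t$. Since $\hat\mu(0)=1$,
\begin{equation}\label{eq:low}
\Delta_t-\Delta_{\tilde g_t}=|\T|\sum_{\xi\ne0}(1-\tilde\chi(\xi))\,t^{-3/2}e^{-\pi|\xi|^2/t}|\hat\mu(\xi)|^2\ge0 .
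\end{equation}
Moreover $\tilde g_t\to0$ in the Schwartz space as $t\to0$.

\begin{lemma}\label{lem:unif}
There is $c_0>0$ such that for every $\eps>0$ there is $C_\eps$ with
\[
\Delta_t\ge c_0t^{-3/2}\mathbf 1_{\{t\ge1\}}\Bc-e^{-c_0t}(\eps\Dc+C_\eps\Bc)\qquad\text{for all }t>0 .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be the cutoff of Section~\ref{sec:1d}. Choose $c_0$ smaller than the constant in Lemma~\ref{lem:core}, and so small that $\|(1-\chi)g_t\|_*\lesssim e^{-2c_0t}$ for $t\ge1$. For $t$ large in terms of $\eps$, the claim follows from Lemma~\ref{lem:core} and Proposition~\ref{prop:second}. For $t$ small in terms of $\eps$, it follows from \eqref{eq:low} and Proposition~\ref{prop:second}.

The remaining $t$ form a compact interval. There $|\Delta_t-\Delta_{t'}|\le\|g_t-g_{t'}\|_*\Dc$. So it suffices to apply Proposition~\ref{prop:int}(b) at the points of a sufficiently fine finite net.
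\end{proof}

\begin{proposition}\label{prop:master}
Let $\nu_0$ be a positive Radon measure with support $(0,\infty)$, and let $A>0$. There are $c,C>0$, depending only on $\nu_0$, $A$ and $\ell$, with the following property. If $\nu\ge\nu_0$ and $\int e^{-c_0t}\dd\nu\le A$, then
\[
\int_0^\infty\Delta_t\dd\nu(t)\ \ge\ c\,\Dc+\Big(c_0\int_1^\infty t^{-3/2}\dd\nu-C\Big)\Bc ,
\]
with the convention $\infty\cdot0=0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:unif}, the negative part of $\Delta_t$ is $\nu$-integrable. Choose compact intervals $U_j\subset(0,\infty)$ around the points $t_j$ of Theorem~\ref{thm:rig}, so that $\sum_j\alpha_j\sup_{t\in U_j}\|g_t-g_{t_j}\|_*\le1/2$. For $c>0$ small enough, the measure
\[
\nu'=4c\sum_{j=0}^M\frac{\alpha_j}{\nu_0(U_j)}\,\nu_0|_{U_j}
\]
satisfies $\nu'\le\nu_0$. Theorem~\ref{thm:rig} and Proposition~\ref{prop:second} give $\int\Delta_t\dd\nu'\ge2c\Dc-C\Bc$. Add to this the integral of Lemma~\ref{lem:unif}, with $\eps=c/A$, against $\nu-\nu'\ge0$.
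\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stiff}]
We may assume $\ell\le1$. By \eqref{eq:cm}, $\int e^{-ct}\dd\nu<\infty$ for every $c>0$. The two expressions
\[
h(g_t)=t^{-1/2}\sum_{v\in\Lambda}e^{-\pi t|v|^2}=t^{-3/2}\sum_{q\in\Lambda^*}e^{-\pi|q|^2/t}
\]
show that $\Wc_K^{\rm hex}$ is finite. Proposition~\ref{prop:master} and Lemma~\ref{lem:chord} give
\[
|\T|\big(\Wc_K(\Gamma,\T)-\Wc_K^{\rm hex}\big)=\int\Delta_t\dd\nu\ge c\Dc-C\int_\Gamma|\kappa|^2 .
\]
Take $b_0=C$. Equality in the theorem forces $\Dc=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We now drop \eqref{eq:standing}. Let $\ell_0$ be as in Lemma~\ref{lem:loop}, let $\rho=|\Gamma|/|\T|$, and let $I(\Gamma)$ be the double integral in \eqref{eq:F}. We first show that there is $\rho_0=\rho_0(p)>0$ such that
\begin{equation}\label{eq:canon}
I(\Gamma)\ge|\T|\,\rho\,e(\rho)\qquad\text{if }0<\rho\le\rho_0,
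\end{equation}
with equality only for hexagonal arrays.

\textbf{Step 1: all loops have length at least $\rho^{-1/2}$.}
Multiply all lengths by $\sqrt\rho$. The new system satisfies \eqref{eq:standing} with $\ell=1$. The kernel becomes a positive multiple of
\[
\int_0^\infty g_t\dd\nu_\rho(t),\qquad\dd\nu_\rho=e^{-\pi\rho t}\,t^{p/2-1}\dd t .
\]
For $\rho\le1$ we have $\nu_\rho\ge\nu_1$, and $\int e^{-c_0t}\dd\nu_\rho$ is bounded independently of $\rho$. Since $p>3$, the integral $\int_1^\infty t^{-3/2}\dd\nu_\rho$ tends to infinity as $\rho\to0$. By Proposition~\ref{prop:master}, $\int\Delta_t\dd\nu_\rho\ge c\Dc$ for small $\rho$. This is \eqref{eq:canon}, together with its equality case.

\textbf{Step 2: removal of the shorter loops.}
We argue by induction on the number of components, noting that both sides of \eqref{eq:canon} vanish for the empty system. Suppose that $\Gamma$ has a loop of length $L$ with $\ell_0\le L<\rho^{-1/2}$. By Lemma~\ref{lem:loop} and $K\ge0$, removing it lowers $I(\Gamma)$ by at least $(J_c+c\rho)L$. On the other hand,
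\[
\frac{\mathrm d}{\mathrm d\rho}\big(\rho\,e(\rho)\big)\le J_c+C_p\rho^{(p-1)/2}.
\]
So the right side of \eqref{eq:canon} is lowered by at most $(J_c+C_p\rho^{(p-1)/2})L$. As $p>3$, this is strictly less than $(J_c+c\rho)L$ when $\rho_0$ is small. Hence \eqref{eq:canon} holds for $\Gamma$, and the inequality is strict.

\textbf{Step 3: large densities.}
Let $\rho>\rho_0$. Multiply the period lattice by an integer $M$. This does not change the energy density. In the larger torus each component has density at most $\rho/M^2$. For large $M$ we can therefore divide the components into groups, each with density in $[\rho_0/3,\rho_0]$. Drop the interactions between different groups and apply \eqref{eq:canon} to each group. Since $e$ is increasing,
\begin{equation}\label{eq:large}
I(\Gamma)\ge|\T|\,\rho\,e(\rho_0/3).
\end{equation}

\textbf{Step 4: conclusion.}
Since $e(\rho)>J_c$ for $\rho>0$, (i) follows from \eqref{eq:canon} and \eqref{eq:large}. Let $\hat\tau=e(\rho_0/3)-J_c$ and $J_c<J<J_c+\hat\tau$. The value $\rho_J(e(\rho_J)-J)$ is negative, while $\Fc_{J,p}\ge0$ if $\rho=0$ or $\rho>\rho_0$. For $0<\rho\le\rho_0$,
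\[
\Fc_{J,p}(\Gamma,\T)\ge\rho\,(e(\rho)-J)\ge\rho_J\,(e(\rho_J)-J).
\]
Equality holds exactly when $\widetilde\Gamma$ is a hexagonal array and $\rho=\rho_J$.
\end{proof}

\section{Proof of Theorem~\ref{thm:tubes}}\label{sec:tubes}

In this section constants may depend on $r_0$. By the tube formula, $|E|=\phi|\Gamma|$ and $\Per(E)=2\pi r_0|\Gamma|$. So $\Gamma$ has density one and the perimeter is the same for all competitors. The bound on the reach gives $|\kappa|\le1/r_0$ and $\mu(B_1(y))\lesssim1$, and loops have length at least $2\pi r_0$. Thus \eqref{eq:standing} holds with $\ell=\min\{1,2\pi r_0\}$.

We also use \cite[Theorem 1]{BLW}: two points of a set of reach at least $r_0$, at Euclidean distance $r<2r_0$, have intrinsic distance at most $2r_0\arcsin(r/2r_0)$. It follows that
\begin{equation}\label{eq:reach}
c_u\ge2|u|/\pi\quad\text{for }|u|\le\pi r_0,\qquad
|\gamma(s)-\gamma(s')|\ge2r_0\quad\text{for }d(s,s')\ge\pi r_0 .
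\end{equation}

Write $\mathcal H(u)=\|u-\phi\|^2_{\dot H^{-1}(\T)}$, and let $\mathcal H_0$ be $|\T|$ times the corresponding energy density of the hexagonal cylinders. The Newton kernel is
\[
\frac1{4\pi|x|}=\int g_t\dd\nu,\qquad\dd\nu=\frac{\mathrm dt}{4\pi\sqrt t}.
\]
Put $\Delta_\nu=\int\Delta_t\dd\nu$ and $\Lc=|\T|\sum_{\xi\ne0}(1-\tilde\chi(\xi))|\hat\mu(\xi)|^2|\xi|^{-2}$. Integrate \eqref{eq:low} over $0<t<1$, and use Proposition~\ref{prop:second} for $\tilde g_t$ and Lemma~\ref{lem:unif} for $t\ge1$. This gives $\Lc\lesssim\Delta_\nu+C\Dc$. With Proposition~\ref{prop:master}, we obtain
\begin{equation}\label{eq:coul}
\Delta_\nu\ge c(\Dc+\Lc)-C\int_\Gamma|\kappa|^2 .
\end{equation}

\textbf{Step 1: a radial model of the tubes.}
Let $\varrho(x)=\pi^{-1}(r_0^2-|x|^2)^{-1/2}$ on $B_{r_0}$, and $\varrho=0$ outside. Its integral along every chord of the ball is one. So $\int\varrho=\phi$, and $\varrho*\mu=\chi_E$ when the tubes are straight. By Newton's theorem, the radial function
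\[
k=\varrho*\varrho*\frac1{4\pi|x|}-\frac{\phi^2}{4\pi|x|}
\]
vanishes outside $B_{2r_0}$ and satisfies $|k'(r)|\lesssim r^{-2}$. We claim that
\begin{equation}\label{eq:newton}
\mathcal H(\varrho*\mu)-\mathcal H_0=\phi^2\Delta_\nu+\int_S\int_{-\pi r_0}^{\pi r_0}\big[k(c_u)-k(|u|)\big]\dd u\dd s .
\end{equation}
Indeed, let $k_M=k+\phi^2\int_M^\infty g_t\dd\nu$. This function is continuous and rapidly decaying, and $\hat k_M=O_M(|\xi|^{-5})$. So $\Delta_{k_M}$ is defined, and the left side of \eqref{eq:newton} equals $\phi^2\int_0^M\Delta_t\dd\nu+\Delta_{k_M}$. Let $M\to\infty$. By \eqref{eq:reach}, the pairs with $d(s,s')\ge\pi r_0$ do not contribute in the limit, and neither do the terms $v\ne0$ of $h(k_M)$. For the other pairs we have, uniformly in $M$,
\[
|k_M(c_u)-k_M(|u|)|\lesssim(u^2-c_u^2)\,|u|^{-3}.
\]
By Lemma~\ref{lem:chord}, the integral of the right side is $O(\int|\kappa|^2)$. Dominated convergence proves \eqref{eq:newton}, and with \eqref{eq:coul} we get
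\begin{equation}\label{eq:model}
\mathcal H(\varrho*\mu)-\mathcal H_0\ge c(\Dc+\Lc)-C\int_\Gamma|\kappa|^2 .
\end{equation}

\textbf{Step 2: comparison with the true tubes.}
Let $\Phi\in C^1(\T)$ be the solution of $-\nabla^2\Phi=\varrho*\mu-\phi$ with mean zero. By convexity,
\begin{equation}\label{eq:convex}
\mathcal H(\chi_E)\ge\mathcal H(\varrho*\mu)+2\int_\T\Phi\,(\chi_E-\varrho*\mu).
\end{equation}
For a unit vector $e$, let $\sigma_e$ be the area measure on the disc $B_{r_0}\cap e^\perp$. In tubular coordinates,
\[
\int_\T\Phi\chi_E=\int_S\int\Phi(\gamma+x)\,(1-\kappa\cdot x)\dd\sigma_{\gamma'}(x)\dd s .
\]
We have $\varrho-\sigma_e=e\cdot\nabla\Psi_e$, where $\Psi_e$ is the $BV$ function
\[
\Psi_e(x)=\Big(\frac1\pi\arcsin\frac{x\cdot e}{\sqrt{r_0^2-|x\wedge e|^2}}-\frac12\operatorname{sgn}(x\cdot e)\Big)\mathbf 1_{B_{r_0}}(x).
\]
As $s$ varies, $\Psi_{\gamma'(s)}$ is transported by the infinitesimal rotation $W_s(x)=(x\cdot\gamma')\kappa-(x\cdot\kappa)\gamma'$. Differentiate $s\mapsto\int\Phi(\gamma+x)\Psi_{\gamma'}(x)\dd x$ and integrate over $S$. This gives
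\[
\int_\T\Phi\,(\chi_E-\varrho*\mu)=\int_S\int\Phi(\gamma+x)\dd\lambda_s(x)\dd s,\qquad
\lambda_s=\dv(W_s\Psi_{\gamma'})-(\kappa\cdot x)\,\sigma_{\gamma'} .
\]
The measure $\lambda_s$ has total variation $O(|\kappa|)$, and it is odd under the half-turn $O_s$ about $\gamma'(s)$. Hence
\begin{equation}\label{eq:osc}
\Big|\int_\T\Phi\,(\chi_E-\varrho*\mu)\Big|\lesssim\int_S|\kappa|\,\mathsf o\dd s,\qquad
\mathsf o(s)=\sup_{|x|\le r_0}|\Phi(\gamma+x)-\Phi(\gamma+O_sx)| .
\end{equation}

Write $\Phi=\Phi_0+\tilde k*\mu$, where $\tilde k$ has Fourier transform $\tilde\chi\hat\varrho/(4\pi^2|\xi|^2)$. The function $\Phi_0$ has spectrum in $B_a$, so
\[
\int_\T\sup_{B_2(y)}|\nabla\Phi_0|^2\dd y\lesssim\|\nabla\Phi_0\|_2^2\lesssim\Lc .
\]
The kernel $\tilde k$ is Lipschitz and decays rapidly together with its gradient, so \eqref{eq:test} applies to it. The function $\tilde k*P_y$ is Lipschitz and invariant under the half-turns about the lines of $P_y$. Therefore, for $y\in B_1(\gamma(s))$,
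\[
\mathsf o(s)\lesssim\sup_{B_2(y)}|\nabla\Phi_0|+\bar\delta(y)+\dist(\gamma(s),P_y)+|\gamma'(s)\wedge e_y| .
\]
Averaging over $y$ gives $\int_S\mathsf o^2\lesssim\Dc+\Lc$. From \eqref{eq:model}, \eqref{eq:convex}, \eqref{eq:osc} and Young's inequality we conclude that
\[
\mathcal H(\chi_E)-\mathcal H_0\ge c\,\Dc-C\int_\Gamma|\kappa|^2 .
\]
The theorem follows with $b_0=C$, since equality forces $\Dc=0$. \qed

\begin{thebibliography}{99}

\bibitem{BF} F. S. Bates and G. H. Fredrickson, \emph{Block copolymers---designer soft materials}, Physics Today 52 (1999).

\bibitem{BK} A. Bezdek and W. Kuperberg, \emph{Maximum density space packing with congruent circular cylinders of infinite length}, Mathematika 37 (1990).

\bibitem{BLW} J.-D. Boissonnat, A. Lieutier and M. Wintraecken, \emph{The reach, metric distortion, geodesic convexity and the variation of tangent spaces}, J. Appl. Comput. Topol. 3 (2019).

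\bibitem{CK} H. Cohn and A. Kumar, \emph{Universally optimal distribution of points on spheres}, J. Amer. Math. Soc. 20 (2007).

\bibitem{DR19} S. Daneri and E. Runa, \emph{Exact periodic stripes for minimizers of a local/nonlocal interaction functional in general dimension}, Arch. Ration. Mech. Anal. 231 (2019).

\bibitem{DR24} S. Daneri and E. Runa, \emph{A rigorous approach to pattern formation for isotropic isoperimetric problems with competing nonlocal interactions}, arXiv preprint, June 2024.

\bibitem{dG} P.-G. de Gennes, P. Pincus, R. M. Velasco and F. Brochard, \emph{Remarks on polyelectrolyte conformation}, J. Physique 37 (1976).

\bibitem{FP} M. Faulhuber and P. Petersen, \emph{Uniqueness of the hexagonal lattice's universal optimality}, arXiv:2611.06278.

\bibitem{GS} A. Giuliani and R. Seiringer, \emph{Periodic striped ground states in Ising models with competing interactions}, Comm. Math. Phys. 347 (2016).

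\bibitem{GR} M. Goldman and E. Runa, \emph{On the optimality of stripes in a variational model with non-local interactions}, Calc. Var. Partial Differential Equations 58 (2019).

\bibitem{MS} C. B. Muratov and T. M. Simon, \emph{Wigner crystallization in the plane}, arXiv:2612.00414.

\bibitem{Od} T. Odijk, \emph{Polyelectrolytes near the rod limit}, J. Polym. Sci. Polym. Phys. Ed. 15 (1977).

\bibitem{OH} J. O'Hara, \emph{Energy of a knot}, Topology 30 (1991).

\bibitem{OAI} OpenAI, \emph{Universal optimality of the triangular lattice}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{PS} M. Petrache and S. Serfaty, \emph{Crystallization for Coulomb and Riesz interactions as a consequence of the Cohn--Kumar conjecture}, Proc. Amer. Math. Soc. 148 (2020).

\bibitem{RPW} D. G. Ravenhall, C. J. Pethick and J. R. Wilson, \emph{Structure of matter below nuclear saturation density}, Phys. Rev. Lett. 50 (1983).

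\bibitem{Re} D. Reggiani, \emph{Global minimality of lamellae for isotropic Ohta--Kawasaki and Yukawa energies}, arXiv:2610.08485.

\bibitem{SF} J. Skolnick and M. Fixman, \emph{Electrostatic persistence length of a wormlike polyelectrolyte}, Macromolecules 10 (1977).

\bibitem{Th} F. Theil, \emph{A proof of crystallization in two dimensions}, Comm. Math. Phys. 262 (2006).

\bibitem{Cal} \emph{A calibration approach to lamellar minimizers of the Ohta--Kawasaki and Yukawa energies}, arXiv:2612.39434.

\bibitem{LD} \emph{Crystallization in the two-dimensional liquid drop model}, arXiv:2612.33577.

\end{thebibliography}
\end{document}
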